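# Airy universality at the edge of Macdonald measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tracy and Widom asked which limit laws arise when the Schur functions in the Schur measure are replaced by their generalizations, and settled the case of Schur $Q$-functions. We treat Macdonald functions with arbitrary fixed $q,t\in(-1,1)$. For two equal specializations, the longest rows converge jointly to the Airy point process. The $(q,t)$-deformed multilayer polynuclear growth model converges to the Airy line ensemble. For the $\alpha$-specialization with any aspect ratio and $q,t\in[0,1)$, the first row has Tracy–Widom fluctuations. The main tool is a norm estimate showing that a simple vertex operator adds a long first row to a Macdonald function, up to an exponentially small error.

## 1. Results

Fix $q,t\in(-1,1)$ and put
$$\kappa_r=\frac{1-t^r}{1-q^r},\qquad \kappa=\kappa_1 .$$
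For a sequence $x=(x_r)_{r\ge1}$ and a symmetric function $F$, let $F[x]$ be the value of $F$ at $p_r=x_r/\kappa_r$. Let $P_\lambda$ and $Q_\lambda=b_\lambda P_\lambda$ be the Macdonald functions [M, Ch. VI]. The *Macdonald measure* [BC] is
$$\mathbb M_{x,y}(\lambda)=\frac{P_\lambda[x]\,Q_\lambda[y]}{Z(x,y)},\qquad Z(x,y)=\exp\sum_{r\ge1}\frac{x_ry_r}{r\kappa_r}.$$
Since $b_\lambda>0$, it is a probability measure whenever $x=y$ is real and $Z$ is finite. The $\alpha$-specialization of [TW], with $n$ variables equal to $\alpha$, is $x_r=n\kappa_r\alpha^r$. The Plancherel specialization is $x=(\theta,0,0,\dots)$.

Let $\mathsf a_1>\mathsf a_2>\cdots$ be the Airy point process, and let $F_2$ be the distribution function of $\mathsf a_1$.

**Theorem 1.** *Let $x$ be real and exponentially decaying. Suppose that $2\sum_r x_r\cos r\varphi$ attains its maximum over $[-\pi,\pi]$ only at $\varphi=0$, and that $\sum_r r^2x_r>0$. Put*
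$$c=2\sum_r x_r,\qquad d=\Big(\sum_r r^2x_r\Big)^{1/3}.$$
*If $\lambda\sim\mathbb M_{nx,nx}$, then for every $k$, as the real parameter $n\to\infty$,*
$$\Big(\frac{\lambda_i-cn}{d\,n^{1/3}}\Big)_{i\le k}\Longrightarrow(\mathsf a_i)_{i\le k}.$$
*More strongly, the total variation distance between the laws of $(\lambda_i)_{i\le k}$ and $(\lfloor cn+dn^{1/3}\mathsf a_i\rfloor)_{i\le k}$ tends to $0$.*

The hypothesis holds for every nonzero specialization
$$x_r=\gamma\mathbf 1_{r=1}+\kappa_r\sum_i\alpha_i^r+(-1)^{r-1}\sum_i\beta_i^r$$
with $\gamma\ge0$ and summable $\alpha_i,\beta_i\in[0,1)$. Indeed, the first two terms have nonnegative coefficients, and a parameter $\beta$ contributes $1-(1-\beta^2)|1+\beta e^{i\varphi}|^{-2}$ to the cosine series. For $x_r=\kappa_r\alpha^r$, the formulas for $c,d$ at the boundary point $(q,t)=(0,-1)$ give exactly the constants $c_1(\alpha,1),c_2(\alpha,1)$ of [TW].

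The *Macdonald–Plancherel measure* $M_N$ is the Plancherel case conditioned on $|\lambda|=N$.

**Corollary 2.** *Under $M_N$, for every $k$,*
$$\Big(\frac{\lambda_i-2\sqrt{\kappa N}}{(\kappa N)^{1/6}}\Big)_{i\le k}\Longrightarrow(\mathsf a_i)_{i\le k}.$$

Next we define the dynamics. Put $e_\lambda=b_\lambda^{1/2}P_\lambda$ and write $p_1e_\mu=\sum_\lambda\beta(\mu,\lambda)e_\lambda$. The numbers $\beta(\mu,\lambda)$ are positive weights on the edges of the Young graph. The *$(q,t)$-PNG model* is a random right-continuous path $\lambda(s)$, $-n\le s\le n$, in the Young graph, which starts and ends at $\varnothing$. Its density with respect to Lebesgue measure on the jump times is proportional to the product of the weights of the edges traversed, in either direction. At $q=t$ all weights equal $1$, and this is the multilayer model of Prähofer and Spohn [PS].

Interpolate each $\lambda_i$ linearly between integer times, and set
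$$\mathcal L_i^n(u)=n^{-1/3}\big(\lambda_i(n^{2/3}u)-2n\big).$$

**Theorem 3.** *The ensemble $(\mathcal L^n_i(u))_{i\ge1}$ converges in law, uniformly on compact subsets of $\mathbb N\times\mathbb R$, to $(\mathcal A_i(u)-u^2)_{i\ge1}$, where $\mathcal A$ is the Airy line ensemble.*

The last theorem is the direct Macdonald analogue of the theorem in [TW].

**Theorem 4.** *Let $q,t\in[0,1)$, $0<\alpha<1$, and let $\tau=m/n>0$ be fixed. Let $\lambda$ have the Macdonald measure whose two specializations consist of $m$ and $n$ variables equal to $\alpha$. Let $\xi_0$ minimize the strictly convex function*
$$v(\xi)=\sum_r\kappa_r\alpha^r(\tau e^{r\xi}+e^{-r\xi}),\qquad |\xi|<\log(1/\alpha),$$
*and put $c=v(\xi_0)$, $d=(v''(\xi_0)/2)^{1/3}$. Then $\mathbb P(\lambda_1\le cn+dn^{1/3}s)\to F_2(s)$.*

### Previous results

Joint edge laws were known for special parameters.

* For $q=t$, see [BDJ, BOO, J1, J2, O1, PS]. This case is determinantal.
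* For $(q,t)=(0,-1)$, see [TW] for the first row and Matsumoto [Ma] for all rows of the shifted Plancherel measure. This case is Pfaffian. Matsumoto also considered the first row of the Hall–Littlewood measure ($q=0$), and singled out the quantity that is $cn$ in Theorem 1.
* The *columns* at $q=0$, equivalently the rows at $t=0$, are tied to the stochastic six-vertex model. See Dimitrov [Di] for one-point limits and Aggarwal, Corwin and Hegde [ACH] for the Airy line ensemble.

For general fixed $(q,t)$, Borodin [B] showed that the single statistic $\ell(\lambda)$ behaves as in the Schur case for a class of Macdonald measures. The case $k=1$ of Corollary 2 is within reach of his method. Gorin [G] recently proved the law of large numbers on the scale $|\lambda|$ for all Macdonald coherent measures. For $M_N$ it states that $\lambda_1=o(N)$.

To my knowledge, no edge limit for a second row or for several times was known for general $(q,t)$, even for the rows of the Hall–Littlewood measure. No determinantal or Pfaffian structure is known there. The answer differs from that in the Jack limit $t=q^{\beta/2}$, $q\to1$, where the edge law depends on $\beta$ [GH]. For fixed $(q,t)$ it is always the $\beta=2$ law. We do not obtain the joint law of several rows for unequal specializations.

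### Method

Section 3 contains the key new estimate. Section 4 combines it with a Gessel-type identity, which is a transposed form of Borodin's observation, to express the law of the top $k$ rows by contour integrals. Section 5 takes the limit. Section 6 proves Theorem 3 without any monotone coupling of line ensembles.

## 2. Preliminaries

Fix $\rho$ with $\max(|q|,|t|)<\rho<1$. Constants $C,\delta>0$ may change from line to line and never depend on $n$. The symbol $\oint$ denotes integration against $dz/(2\pi i z)$ in each variable. Put
$$\Pi(u)=\exp\sum_r\frac{\kappa_ru^r}{r}=\frac{(tu;q)_\infty}{(u;q)_\infty}=\frac{f(u)}{1-u},\qquad f(u)=\frac{(tu;q)_\infty}{(qu;q)_\infty}.$$
The function $f$ is analytic and zero-free on $|u|\le1/\rho$, and $f(1)>0$. So the Taylor coefficients of $\Pi$ satisfy
$$\Pi_j=f(1)+O(\rho^j),\qquad j\ge0. \tag{1}$$

The Macdonald scalar product on the ring $\Lambda$ of symmetric functions is $\langle p_\lambda,p_\mu\rangle=\delta_{\lambda\mu}z_\lambda\prod_i\kappa_{\lambda_i}^{-1}$. It is positive definite, and the $e_\lambda$ form an orthonormal basis. The adjoint of multiplication by $p_r$ is $r\kappa_r^{-1}\partial/\partial p_r$. The Cauchy identity reads
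$$E(x):=\exp\sum_r\frac{x_rp_r}{r}=\sum_\lambda e_\lambda[x]\,e_\lambda,\qquad \sum_\lambda e_\lambda[x]e_\lambda[y]=Z(x,y).$$
By Cauchy–Schwarz, the last sum converges absolutely for all exponentially decaying complex $x,y$.

We have $b_\lambda=\prod_{\square\in\lambda}b_\lambda(\square)$, where a box with arm $a$ and leg $l$ has
$$b_\lambda(\square)=\frac{1-q^at^{l+1}}{1-q^{a+1}t^l},\qquad|\log b_\lambda(\square)|\le C\rho^{a+l}. \tag{2}$$
Let $B_i(\lambda)$ be the product of $b_\lambda(\square)$ over row $i$. Arms in a row are distinct, and the boxes with $a<\lambda_i-\lambda_{i+1}$ have $l=0$. Hence, uniformly in $i$ and $\lambda$,
$$|\log B_i(\lambda)|\le C,\qquad B_i(\lambda)=f(1)\big(1+O(\rho^{\lambda_i-\lambda_{i+1}})\big). \tag{3}$$

## 3. Adding a long row

Let $\Gamma(z)$ be multiplication by $\exp\sum_r\kappa_rp_rz^r/r$. Its coefficientwise adjoint is $\Gamma^\perp(z)=\exp\sum_rz^r\partial/\partial p_r$, which adjoins a variable $z$. They satisfy $\Gamma^\perp(w)\Gamma(z)=\Pi(zw)\Gamma(z)\Gamma^\perp(w)$. Define
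$$V(w)=\Gamma(w)^{-1}\Gamma^\perp(1/w)=\sum_{m\in\mathbb Z}V_mw^{-m},\qquad V^*(z)=\Gamma(z)\Gamma^\perp(1/z)^{-1}=\sum_{m\in\mathbb Z}V_m^*z^m .$$
The operator $V_m$ lowers degree by $m$, and $V_m^*$ is its adjoint.

For $q=t$ and for $q=0$, the $V_m^*$ are the operators of Bernstein and of Jing [Ji], which add a first row exactly. This fails for general $(q,t)$. We show that it remains almost true when the new row is long. Define the isometry $R_me_\nu=e_{(m,\nu)}$ for $\nu_1\le m$.

**Proposition 5.** *Let $F\in\Lambda$ have degree at most $N$.*

*(a) For every $m$, both $\|V_mF\|^2$ and $\|V_m^*F\|^2$ are at most $C(N+1)^3\|F\|^2$.*

*(b) If $F\in\operatorname{span}\{e_\nu:\nu_1\le h\}$ and $m>h\ge0$, then*
$$\big\|f(1)^{-1/2}V_m^*F-R_mF\big\|\le C(N+1)\,\rho^{(m-h)/2}\,\|F\|.$$

*Here $C$ depends only on $q,t,\rho$.*

*Proof.* Different degrees are orthogonal, so we may take $F$ real and homogeneous of degree $N$. Put
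$$\mathcal N=\Gamma(z)\Gamma(w)^{-1}\Gamma^\perp(1/w)\Gamma^\perp(1/z)^{-1}.$$
Then $\langle F,\mathcal NF\rangle$ is a Laurent polynomial $L(u)=\sum_{|j|\le N}L_ju^j$ in $u=z/w$, and $L(1)=\|F\|^2$. The commutation relation gives $V(w)V^*(z)=\Pi(u)\mathcal N$ and $V^*(z)V(w)=\Pi(1/u)\mathcal N$. Therefore, as formal series,
$$\sum_m\|V_m^*F\|^2u^m=\Pi(u)L(u),\qquad\sum_m\|V_mF\|^2u^m=\Pi(1/u)L(u). \tag{4}$$

Let $|z|=|w|=1$. Only the modes $r\le N$ contribute to $L$, so we may replace $\mathcal N$ by $e^Ae^{-A^*}$. Here $A$ is multiplication by $\eta=\sum_{r\le N}\kappa_r(z^r-w^r)p_r/r$, and $A^*$ is its Hermitian adjoint. Since $[A^*,A]=\|\eta\|^2$, this operator is $e^{\|\eta\|^2/2}$ times the unitary Weyl operator $e^{A-A^*}$. Also
$$\|\eta\|^2\le4\sum_{r\le N}\kappa_r/r\le4\log(N+1)+C.$$
Thus $|L|\le C(N+1)^2\|F\|^2$ on the unit circle, and the same bound holds for each $L_j$. Part (a) follows from (4) and (1).

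For (b), recall the branching rule
$$P_\lambda(z,\xi_1,\xi_2,\dots)=\sum_\mu\psi_{\lambda/\mu}\,z^{|\lambda|-|\mu|}P_\mu(\xi_1,\xi_2,\dots),$$
summed over horizontal strips $\lambda/\mu$. The top power of $z$ is $z^{\lambda_1}$. It comes only from $\mu=(\lambda_2,\lambda_3,\dots)$, and $\psi_{\lambda/\mu}=1$ there because both functions are monic. Hence
$$V_je_\lambda=0\quad(j>\lambda_1),\qquad V_me_{(m,\nu)}=B_1((m,\nu))^{1/2}e_\nu. \tag{5}$$

By the first relation, the second series in (4) has no powers above $u^h$. Multiplying it by $\Pi(1/u)^{-1}$ shows that $L_j=0$ for $j>h$. The first identity in (4), together with (1), now gives
$$\|V_m^*F\|^2=\sum_{j\le h}L_j\Pi_{m-j}=\Big(f(1)+O\big((N+1)^2\rho^{m-h}\big)\Big)\|F\|^2. \tag{6}$$

By the second relation in (5), the orthogonal projection of $V_m^*F$ onto $\operatorname{span}\{e_\lambda:\lambda_1=m\}$ is
$$\sum_\nu\langle F,e_\nu\rangle B_1((m,\nu))^{1/2}e_{(m,\nu)}.$$
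By (3), this is within $C\rho^{m-h}\|F\|$ of $f(1)^{1/2}R_mF$. It therefore accounts for the whole main term in (6). By Pythagoras, the rest of $V_m^*F$ has squared norm at most $C(N+1)^2\rho^{m-h}\|F\|^2$. ∎

## 4. A formula for the top $k$ rows

### 4.1 A Gessel-type identity

Let $\sigma(j)=1/(1+q^j)$ for $j\in\mathbb Z$. At $q=0$ this means $0,\frac12,1$ for $j<0$, $j=0$, $j>0$. We have $|\sigma(j)-\mathbf 1_{j>0}|\le C\rho^{|j|}$. For an integer $h\ge1$, define
$$O_h(\lambda)=\prod_{j=1}^{\lambda_1}\Big(1-\sigma(j-h)\big(1-t^{\lambda'_j}\big)\Big)=\prod_{j\ge1}\frac{1+q^{h-j}t^{\lambda_j'}}{1+q^{h-j}},$$
where the second form requires $q\ne0$. A factor with $j\le h$ is $1+O(\rho^{h-j})$. A factor with $h<j\le\lambda_1$ has modulus at most $\rho(1+C\rho^{j-h})$. Hence
$$|O_h(\lambda)-\mathbf 1_{\lambda_1\le h}|\le C\rho^{|\lambda_1-h|}. \tag{7}$$

Put $\hat\sigma(u)=\sum_j\sigma(j)u^j$ for $|q|<|u|<1$. Expanding $\sigma(j)$ in powers of $q^{|j|}$ gives
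$$\hat\sigma(u)=\frac12+\sum_{l\ge0}(-1)^l\Big(\frac{q^lu}{1-q^lu}+\frac{q^{l+1}}{u-q^{l+1}}\Big).$$
So $\hat\sigma$ is meromorphic on $\mathbb C\setminus\{0\}$, with poles only at integer powers of $q$. Near $u=1$ it equals $(1-u)^{-1}+O(1)$.

Finally, put
$$c_h=\prod_{j\ge h}(1+q^j),\quad G_{x,y}(z)=\exp\sum_r\frac{x_rz^r-y_rz^{-r}}r,\quad\mathcal C_r(z,w)=\det\Big[\frac1{1-w_j/z_i}\Big]_{i,j=1}^r .$$

**Proposition 6.** *For exponentially decaying complex $x,y$,*
$$\sum_\lambda O_h(\lambda)\frac{e_\lambda[x]e_\lambda[y]}{Z(x,y)}=c_h\sum_{r\ge0}\frac{(-1)^r}{r!}\oint\mathcal C_r(z,w)\prod_{i=1}^r\hat\sigma\Big(\frac{w_i}{z_i}\Big)\Big(\frac{w_i}{z_i}\Big)^h\frac{G_{x,y}(z_i)}{G_{x,y}(w_i)}.$$
*The contours are circles in the annulus where the series for $\log G_{x,y}$ converges, with $\rho<|w_j/z_i|<1$.*

The parameter independence used in the proof is Borodin's observation [B, §3]. For $t=0$, compare [IMS].

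*Proof.* We first show that the left side, as a graded formal series in $x,y$, does not depend on $t$. By continuity of its coefficients we may assume $q\neq0$.

Use Macdonald's difference operator in $\xi_1,\dots,\xi_N$ with the two parameters exchanged [M, VI.3–4]:
$$\mathcal D=\sum_{I\subset\{1,\dots,N\}}q^{(h-N)|I|+\binom{|I|}2}\prod_{i\in I,\,j\notin I}\frac{q\xi_i-\xi_j}{\xi_i-\xi_j}\prod_{i\in I}T_i ,$$
where $T_i$ replaces $\xi_i$ by $t\xi_i$. Its eigenvalue on $P_\mu(\xi;t,q)$ is
$$\prod_{j\le N}(1+q^{h-j}t^{\mu_j})=O_h(\mu')\prod_{j\le N}(1+q^{h-j}).$$
Apply $\mathcal D$ to
$$\mathcal K=\sum_\mu P_\mu(\xi;t,q)Q_\mu(\eta;t,q)=\exp\sum_r\frac{p_r(\xi)p_r(\eta)}{r\kappa_r}.$$
Each $T_i$ multiplies $\mathcal K$ by $\exp(-\sum_r(1-q^r)\xi_i^rp_r(\eta)/r)$. So $\mathcal D\mathcal K/\mathcal K$ does not depend on $t$. Divide by $\prod_{j\le N}(1+q^{h-j})$, let $N\to\infty$, and set $p_r(\xi)=(-1)^{r-1}x_r$ and $p_r(\eta)=(-1)^{r-1}y_r$. By duality [M, VI (5.1)], the $\mu$-th term of $\mathcal K$ becomes $e_{\mu'}[x]e_{\mu'}[y]$. This proves the independence.

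All the series converge absolutely, so we may now set $t=q$. The measure becomes the complex Schur measure with power sums $x,y$. The sets $\{j-\lambda'_j\}_{j\ge1}$ and $\{\lambda_i-i+1\}_{i\ge1}$ partition $\mathbb Z$, so at $t=q$
$$O_h(\lambda)=c_h\prod_{i\ge1}\big(1-\sigma(\lambda_i-i+1-h)\big).$$
By Okounkov's theorem [O2], the points $\lambda_i-i+1$ have determinantal correlation functions with kernel
$$K(a,b)=\oint\frac{z^{-a}w^b}{1-w/z}\,\frac{G_{x,y}(z)}{G_{x,y}(w)}.$$
Expand the product in correlation functions and sum over positions. This gives the stated formula. The expansion converges absolutely, because $\prod_i(1+|\sigma(\lambda_i-i+1-h)|)\le C^{1+\sqrt{|\lambda|}}$ and $\sum_\lambda R^{|\lambda|}|s_\lambda[x]s_\lambda[y]|<\infty$ for some $R>1$. ∎

### 4.2 Removing $k$ rows

In this subsection $x$ is as in Theorem 1 and $G=G_{nx,nx}$. Let
$$\Omega=E(nx)/Z(nx,nx)^{1/2},$$
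so that $\mathbb M_{nx,nx}(\lambda)=\langle\Omega,e_\lambda\rangle^2$. For integers $m_1>\dots>m_k>h\ge1$, put
$$W=f(1)^{-k/2}V_{m_k}\cdots V_{m_1}\Omega,\qquad T(m;h)=\sum_\nu O_h(\nu)\langle W,e_\nu\rangle^2 ,$$
where the operators are applied degree by degree. We evaluate $T$ in two ways. Call a quantity *negligible* if it is $O(n^{-A})$ for every $A$.

**Lemma 7.** *Suppose that $m_1\le Cn$ and that all gaps in $m_1>\dots>m_k>h$ are at least $\delta n^{1/3}$. Then, up to a uniformly negligible error,*
$$T(m;h)=\mathbb E\big[\mathbf 1_{\lambda_1=m_1,\dots,\lambda_k=m_k}\,O_h(\lambda_{k+1},\lambda_{k+2},\dots)\big].$$

*Proof.* The right side is $\sum_{\nu_1\le m_k}O_h(\nu)\langle\Omega,e_{(m,\nu)}\rangle^2$.

For small $\varepsilon>0$, the Cauchy identity gives $\mathbb Ee^{\varepsilon|\lambda|}\le e^{Cn^2}$. The degree $N$ part of $\Omega$ therefore has squared norm at most $e^{Cn^2-\varepsilon N}$. By Proposition 5(a), $\|W\|\le n^C$, and the terms with $|\nu|>n^3$ are negligible in both sums. Put $h'=\lfloor(h+m_k)/2\rfloor$. By (7), the terms with $\nu_1>h'$ are also negligible in both sums.

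Let $\mathcal V$ be the span of the remaining $e_\nu$. Replace the operators $f(1)^{-1/2}V^*_{m_i}$ by $R_{m_i}$ one at a time, starting from $i=k$. Proposition 5 gives, for $F\in\mathcal V$,
$$\big\|\big(f(1)^{-k/2}V_{m_1}^*\cdots V_{m_k}^*-R_{m_1}\cdots R_{m_k}\big)F\big\|\le n^C\rho^{\delta n^{1/3}/4}\|F\|.$$
Pair this with the unit vector $\Omega$. The projection of $W$ onto $\mathcal V$ then differs negligibly in norm from $\sum_{e_\nu\in\mathcal V}\langle\Omega,e_{(m,\nu)}\rangle e_\nu$. Since $O_h$ is bounded, the lemma follows. ∎

For a function $A$ of $z,w\in\mathbb C^{k+r}$, define
$$I_{k,r}[A]=\oint A\;\mathcal C_{k+r}(z,w)\prod_{i\le k}\Big(\frac{w_i}{z_i}\Big)^{m_i}\prod_{i>k}\hat\sigma\Big(\frac{w_i}{z_i}\Big)\Big(\frac{w_i}{z_i}\Big)^h\prod_{i=1}^{k+r}\frac{G(z_i)}{G(w_i)}. \tag{8}$$
For a function $\phi$ of one variable, write
$$\Delta_{ij}(\phi)=\frac{\phi(w_i/z_j)\,\phi(w_j/z_i)}{\phi(z_j/z_i)\,\phi(w_i/w_j)}.$$

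**Lemma 8.** *Take the contours $|z_i|=e^{\varepsilon}$, $|w_i|=e^{-\varepsilon}$, with any sufficiently small $\varepsilon>0$. Then*
$$T(m;h)=c_h\sum_{r\ge0}\frac{(-1)^r}{r!}I_{k,r}[A_r],\qquad A_r=\prod_{i=1}^k\Bigg(\frac{f(w_i/z_i)}{f(1)}\prod_{j=i+1}^{k+r}\frac{z_j}{w_j}\Delta_{ij}(f)\Bigg).$$
*When all variables lie in a fixed thin annulus around the unit circle, $A_r$ is analytic and $|A_r|\le C^{r+1}$. Moreover $A_r(1,\dots,1)=1$.*

*Proof.* The assertions about $A_r$ follow from the properties of $f$.

Let $X(z)=n\sum_r x_rz^r/r$. For any $y$ we have
$$V(w)E(y)=\exp\Big(\sum_r y_rw^{-r}/r\Big)\,E\big((y_r-\kappa_rw^r)_r\big).$$
Iterating and extracting coefficients gives
$$\langle W,e_\nu\rangle=\frac{f(1)^{-k/2}}{Z(nx,nx)^{1/2}}\oint\frac{\prod_{i\le k}w_i^{m_i}e^{X(1/w_i)}}{\prod_{i<j\le k}\Pi(w_i/w_j)}\;e_\nu[\hat y],\qquad\hat y_r=nx_r-\kappa_r\sum_{i\le k}w_i^r .$$
We integrate over $|w_i|=e^{-2\varepsilon}$. All series involved converge absolutely there, because $1/\Pi$ is analytic on $|u|\le1/\rho$.

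Write the second factor $\langle W,e_\nu\rangle$ in the same way, with $w_i=1/z_i$ and $\hat x_r=nx_r-\kappa_r\sum_{i\le k}z_i^{-r}$. Both $\hat x$ and $\hat y$ decay exponentially, uniformly on the contours. So we may sum over $\nu$ under the integral using Proposition 6. Label its variables $z_j,w_j$ with $k<j\le k+r$, on the circles of radii $e^{\pm\varepsilon}$. Its series converges uniformly by Hadamard's inequality. Directly from the definitions,
$$\frac{Z(\hat x,\hat y)}{Z(nx,nx)}=\prod_{i\le k}e^{-X(w_i)-X(1/z_i)}\prod_{i,j\le k}\Pi(w_j/z_i),\qquad G_{\hat x,\hat y}(u)=G(u)\prod_{i\le k}\frac{\Pi(w_i/u)}{\Pi(u/z_i)}.$$

The $r$-th integral is therefore (8) with $A\,\mathcal C_{k+r}$ replaced by
$$\mathcal C_r\big((z_j)_{j>k},(w_j)_{j>k}\big)\prod_{i=1}^k\Bigg(\frac{\Pi(w_i/z_i)}{f(1)}\prod_{j=i+1}^{k+r}\Delta_{ij}(\Pi)\Bigg). \tag{9}$$
With $\phi_0(u)=1/(1-u)$, Cauchy's determinant formula reads
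$$\mathcal C_N(z,w)=\prod_i\phi_0(w_i/z_i)\prod_{i<j}\frac{w_j}{z_j}\Delta_{ij}(\phi_0).$$
Since $\Pi=f\phi_0$, expression (9) equals $A_r\mathcal C_{k+r}$. The only singularities of the integrand near the unit torus are at $z_i=w_j$. So the first $k$ pairs of contours can be moved to the radii $e^{\pm\varepsilon}$. ∎

## 5. Asymptotics

### 5.1 The limit of the integrals

Let $K_{\rm Ai}$ be the Airy kernel and put
$$J_k(s_1,\dots,s_k;s)=\sum_{r\ge0}\frac{(-1)^r}{r!}\int_{(s,\infty)^r}\det[K_{\rm Ai}(s_i,s_j)]_{i,j=1}^{k+r}\,ds_{k+1}\cdots ds_{k+r}.$$
Then $J_0=F_2(s)$. For $s_1>\dots>s_k>s$, inclusion–exclusion identifies $J_k$ as the density of $(\mathsf a_1,\dots,\mathsf a_k)$ on the event $\{\mathsf a_{k+1}\le s\}$. As $s\uparrow s_k$, it increases to the joint density of $(\mathsf a_1,\dots,\mathsf a_k)$.

**Lemma 9.** *Let $G(e^\xi)=e^{n(c\xi+S(\xi))}$. Suppose that $S$ does not depend on $n$ and is analytic near the curve $\gamma(\varphi)=g(\varphi)+i\varphi$, $|\varphi|\le\pi$, where $g$ is real, even and smooth. Put $\xi_0=g(0)$ and assume:*

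1. *$S(\xi)=S(\xi_0)+d^3(\xi-\xi_0)^3/3+O(|\xi-\xi_0|^4)$ with $d>0$;*
2. *$\operatorname{Re}S$ is constant on $\gamma$, and $\operatorname{Re}S'<0$ on $\gamma\setminus\{\xi_0\}$;*
3. *either $q\ge0$ or $g\equiv0$.*

*Put $\ell=dn^{1/3}$. In (8), take the $z_i$ on $e^{\gamma+1/\ell}$ and the $w_i$ on $e^{\gamma-1/\ell}$. Let $A_r$ be independent of $n$, continuous and bounded by $C^{r+1}$ when all variables lie in a fixed neighbourhood of $e^\gamma$, and equal to $1$ when they all equal $e^{\xi_0}$. If $(m_i-cn)/\ell\to s_i$ and $(h-cn)/\ell\to s$, then*
$$\ell^k\sum_{r\ge0}\frac{(-1)^r}{r!}I_{k,r}[A_r]\longrightarrow J_k(s_1,\dots,s_k;s).$$

*Proof.* Assumptions 1 and 2 give $\operatorname{Re}S'(\gamma(\varphi))\le-\delta\varphi^2$ and $S''(\gamma(\varphi))=O(|\varphi|)$. By Taylor's formula,
$$\pm\,n\operatorname{Re}\big(S(\gamma(\varphi)\pm1/\ell)-S(\xi_0)\big)\le-\delta(\ell\varphi)^2+C\ell|\varphi|+C .$$
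For $m\in\{m_1,\dots,m_k,h\}$, divide $G(z)z^{-m}$ and $w^m/G(w)$ by their values at $e^{\xi_0}$. These constants cancel in pairs in (8). Since $m-cn=O(\ell)$, each normalized factor is at most $Ce^{-\delta(\ell\varphi)^2}$.

Since $g$ is Lipschitz, $|1-w/z|\ge\delta/\ell$ on the contours. The compact set $\{e^{\gamma(\varphi)-\gamma(\varphi')}\}$ meets the positive axis only at $1$, and it is the unit circle if $g\equiv0$. By assumption 3, $w/z$ therefore stays away from the other poles of $\hat\sigma$, so $|\hat\sigma(w/z)|\le C\ell$. Hadamard's inequality now gives
$$\ell^k|I_{k,r}[A_r]|\le C^{k+r+1}(k+r)^{(k+r)/2},$$
so we may take the limit term by term.

Substitute $z_i=e^{\xi_0+\zeta_i/\ell}$ and $w_i=e^{\xi_0+\omega_i/\ell}$. By dominated convergence, $\ell^kI_{k,r}[A_r]$ tends to
$$\int\det\Big[\frac1{\zeta_i-\omega_j}\Big]\prod_{i\le k}e^{-s_i(\zeta_i-\omega_i)}\prod_{i>k}\frac{e^{-s(\zeta_i-\omega_i)}}{\zeta_i-\omega_i}\prod_ie^{(\zeta_i^3-\omega_i^3)/3}\frac{d\zeta_i\,d\omega_i}{(2\pi i)^2},$$
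over the lines $\operatorname{Re}\zeta_i=1$ and $\operatorname{Re}\omega_i=-1$. Write each factor with $i>k$ as $\int_s^\infty e^{-s_i(\zeta_i-\omega_i)}ds_i$, and use
$$K_{\rm Ai}(a,b)=\iint\frac{e^{\zeta^3/3-a\zeta-\omega^3/3+b\omega}}{\zeta-\omega}\frac{d\zeta\,d\omega}{(2\pi i)^2}.$$
This gives the $r$-th integral in $J_k$. ∎

Let $H_n$ be a set of $\lfloor\sqrt\ell\rfloor$ consecutive integers starting at $\lfloor cn+\ell s\rfloor$, and let $\overline O$ be the average of $O_h$ over $h\in H_n$. By (7),
$$\mathbf 1_{\lambda_1\le\min H_n}-C\ell^{-1/2}\le\overline O(\lambda)\le\mathbf 1_{\lambda_1\le\max H_n}+C\ell^{-1/2}. \tag{10}$$

### 5.2 Proof of Theorem 1

The cosine series has mean zero and is not constant, so $c>0$. We have $S(\xi)=2\sum_rx_r\sinh(r\xi)/r-c\xi$. On the imaginary axis, $\operatorname{Re}S=0$ and $S'(i\varphi)=2\sum_r x_r\cos r\varphi-c$. Thus Lemma 9 applies with $g\equiv0$.

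Fix $s_1>\dots>s_k>s$ and let $m_i=\lfloor cn+\ell s_i\rfloor$. By Lemmas 8 and 9, and since $c_h\to1$,
$$\ell^kT(m;h)\to J_k(s_1,\dots,s_k;s)\qquad\text{uniformly in }h\in H_n.$$
Average Lemma 7 over $h\in H_n$ and use $\overline O\le1+C\ell^{-1/2}$. This gives
$$\liminf_{n\to\infty}\ \ell^k\,\mathbb P\big(\lambda_i=\lfloor cn+\ell s_i\rfloor\text{ for }i\le k\big)\ge J_k(s_1,\dots,s_k;s).$$

The expression under the $\liminf$ is a probability density $\mathfrak p_n$ on $\mathbb R^k$. Letting $s\uparrow s_k$, we get $\liminf\mathfrak p_n\ge\mathfrak p$ almost everywhere, where $\mathfrak p$ is the density of $(\mathsf a_i)_{i\le k}$. By dominated convergence,
$$\int|\mathfrak p-\mathfrak p_n|=2\int(\mathfrak p-\mathfrak p_n)_+\to0.$$
Both assertions follow. ∎

### 5.3 Proof of Corollary 2

Put $D(\lambda)=\langle p_1^{|\lambda|},e_\lambda\rangle$. Under the Plancherel specialization, $|\lambda|$ is Poisson with mean $\theta^2/\kappa$, and $M_N(\lambda)=\kappa^ND(\lambda)^2/N!$. The adjoint of multiplication by $p_1$ is $\kappa^{-1}\partial/\partial p_1$. Hence, for $|\mu|=N$ and $|\lambda|=N+1$,
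$$\sum_\mu\beta(\mu,\lambda)D(\mu)=D(\lambda),\qquad\sum_\lambda\beta(\mu,\lambda)D(\lambda)=\frac{N+1}\kappa D(\mu).$$
The edge weights are positive by (12) below. So $\kappa^{N+1}D(\mu)\beta(\mu,\lambda)D(\lambda)/(N+1)!$ is a coupling of $M_N$ and $M_{N+1}$ with $\mu\subset\lambda$.

With probability tending to $1$, a sample of $M_N$ can therefore be sandwiched between Poissonized samples with $\theta_\pm^2=\kappa(N\pm N^{3/5})$. Apply Theorem 1 with $x=(1,0,\dots)$ and $n=\theta_\pm$. Since $2\theta_\pm=2\sqrt{\kappa N}+o(N^{1/6})$, the joint distribution functions converge as claimed. ∎

### 5.4 Proof of Theorem 4

The Schur measure arising in Proposition 6 is in general signed here, so we construct the contour directly. We have $G(z)=\Pi(\alpha z)^m/\Pi(\alpha/z)^n$ and
$$S(\xi)=\tau\log\Pi(\alpha e^\xi)-\log\Pi(\alpha e^{-\xi})-c\xi .$$
The function $v$ blows up at both ends of its interval, so $\xi_0$ exists. Since $S'=v-c$, assumption 1 of Lemma 9 holds. All zeros and poles of $\Pi$ lie in $[1,\infty)$, so $S$ continues analytically to $0<|\operatorname{Im}\xi|<2\pi$.

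From
$$\log\Pi(u)=\sum_{j\ge0}\int_{tq^j}^{q^j}\frac{u\,da}{1-au},\qquad\operatorname{Im}\frac u{1-au}=\frac{\operatorname{Im}u}{|1-au|^2},$$
we get $\operatorname{Im}S(b+i\varphi)=\Psi(b,\varphi)\sin\varphi-c\varphi$, where $\Psi$ is positive and nonincreasing in $\varphi\in(0,\pi]$. So $\varphi^{-1}\operatorname{Im}S$ has strictly negative $\varphi$-derivative there. Since $\partial_\varphi\operatorname{Im}S=\operatorname{Re}S'$, it follows that
$$0<\varphi\le\pi\ \text{ and }\ \operatorname{Im}S\le0\quad\Longrightarrow\quad\operatorname{Re}S'<0. \tag{11}$$

Near $\xi_0$, write $S-S(\xi_0)=\chi^3$, with $\chi$ conformal, real on the real axis, and $\chi'(\xi_0)>0$. The preimage of the imaginary axis under $\chi$ is an arc $g(\varphi)+i\varphi$ with $g$ even. On it $\operatorname{Re}S=S(\xi_0)$, and $\operatorname{Im}S<0$ for small $\varphi>0$.

Continue this level curve by the implicit function theorem. Along it,
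$$\frac d{d\varphi}\operatorname{Im}S=(1+g'^2)\operatorname{Re}S'.$$
By (11), $\operatorname{Im}S$ and $\operatorname{Re}S'$ both remain negative.

The curve cannot escape horizontally. The product formula shows that $|\Pi|$ is uniformly bounded on the circles $|u|=q^{-j-1/2}$, $j\ge0$, or on all large circles if $q=0$. So there are $b_j\to\infty$ such that $\operatorname{Re}S\le C-cb_j$ on $\operatorname{Re}\xi=b_j$, and $\operatorname{Re}S\ge cb_j-C$ on $\operatorname{Re}\xi=-b_j$. Away from $\xi_0$ the curve thus stays in a compact set on which $\operatorname{Re}S'<0$, and it extends to $\varphi=\pi$. Together with its mirror image it satisfies assumption 2.

Now apply Proposition 6 on the circles of radii $e^{\pm1/\ell}$. Deform all contours simultaneously through $\exp(ag(\varphi)+i\varphi\pm1/\ell)$, $0\le a\le1$. For large $n$ these curves meet the positive axis only inside $(\alpha,1/\alpha)$, and a ratio $w_j/z_i$ is positive only when it equals $e^{-2/\ell}$. So no pole is crossed.

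Lemma 9 with $k=0$ and $A_r=1$ gives $\mathbb E\overline O\to F_2(s)$. The theorem follows from (10) and the continuity of $F_2$. ∎

## 6. Proof of Theorem 3

We use the following theorem of Aggarwal and Huang [AH], written here for Brownian motions of variance $2$.

> Let $(\mathcal L_i)_{i\ge1}$ be a line ensemble on $\mathbb R$ with the Brownian Gibbs property of [CH]. Suppose that for each $\varepsilon>0$ there is $K$ with $\mathbb P(|\mathcal L_1(u)+u^2|\le\varepsilon u^2+K)\ge1-\varepsilon$ for all $u$. Then $\mathcal L$ has the law of $\mathcal A_i(u)-u^2+\mathfrak lu+\mathfrak c$, with $(\mathfrak l,\mathfrak c)$ independent of $\mathcal A$.

**Step 1: weights and marginals.** Let $\lambda$ be obtained from $\mu$ by adding a box in row $i$. By the Pieri rule [M, VI (6.24)], the coefficient of $P_\lambda$ in $p_1P_\mu$ is $\psi'=\prod b_\lambda(\square)/b_\mu(\square)$, where the product runs over the boxes above the new one. Since $b_\lambda/b_\mu=\psi'B_i(\lambda)/B_i(\mu)$,
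$$\beta(\mu,\lambda)=\big(\psi'\,B_i(\mu)/B_i(\lambda)\big)^{1/2}. \tag{12}$$
By (2) and (3), $0<\beta\le C$.

Let $U$ be multiplication by $p_1$, and let $U_i$ be the part of $U$ that adds a box in row $i$. Each $U_i$ is a weighted shift of the basis, so $\|U_i\|\le C$. Put $Y=U+U^*$. Since $[U^*,U]=1/\kappa$,
$$e^{aY}1=e^{a^2/2\kappa}e^{ap_1}. \tag{13}$$
The total weight of paths is therefore $\langle1,e^{2nY}1\rangle=e^{2n^2/\kappa}$, and half the number of jumps is Poisson with mean $2n^2/\kappa$. Also, $\lambda(s)$ has the Plancherel-specialized Macdonald measure with $\theta=\sqrt{n^2-s^2}$. By Theorem 1, for each fixed $u$,
$$\big(n^{-1/3}(\lambda_i(n^{2/3}u)-2n)\big)_{i\ge1}\Longrightarrow(\mathsf a_i-u^2)_{i\ge1}. \tag{14}$$

**Step 2: tightness.** We adapt Davies' method for heat kernel bounds [Da]. Let $N_+$ and $N_-$ count the up and down jumps of row $i$ during $(s_0,s_1]$, where $-n<s_0<s_1<n$. Put $r(s)=\sqrt{(n-s)/(n+s)}$. We claim that for $a_\pm>0$,
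$$\mathbb E\,a_+^{N_+}a_-^{N_-}\le\exp\Big(C\int_{s_0}^{s_1}\big|r(a_+-1)+r^{-1}(a_--1)\big|\,ds\Big). \tag{15}$$

The left side equals
$$e^{-2n^2/\kappa}\big\langle e^{(n-s_1)Y}1,\ e^{(s_1-s_0)Y'}e^{(n+s_0)Y}1\big\rangle,\qquad Y'=Y+(a_+-1)U_i+(a_--1)U_i^* .$$
All matrix entries are nonnegative. By monotone convergence it suffices to prove the bound with the middle evolution compressed to degrees at most $N$, uniformly in $N$. The following computation is then finite-dimensional.

Let $\mathsf D$ be the degree operator and put $F(s)=r(s)^{\mathsf D}e^{(s-s_0)Y'}e^{(n+s_0)Y}1$. We have $r'/r=-n/\theta^2$ and $(r+r^{-1})/2=n/\theta$. So $F$ solves a linear equation whose generator has symmetric part
$$\frac n{\theta^2}(\theta Y-\mathsf D)+\frac12\big(r(a_+-1)+r^{-1}(a_--1)\big)(U_i+U_i^*).$$
As quadratic forms, $\mathsf D\ge p_1\partial/\partial p_1=\kappa UU^*$, and
$$\kappa UU^*-\theta Y+\theta^2/\kappa=\kappa(U-\theta/\kappa)(U^*-\theta/\kappa)\ge0.$$
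So the first term of the symmetric part is at most $n/\kappa$. By Gronwall's inequality, $\|F(s_1)\|$ is at most $e^{n(s_1-s_0)/\kappa}\|F(s_0)\|$ times the right side of (15). By (13),
$$\|F(s_0)\|\le e^{n(n+s_0)/\kappa},\qquad\|r(s_1)^{-\mathsf D}e^{(n-s_1)Y}1\|=e^{n(n-s_1)/\kappa}.$$
The three exponents add up to $2n^2/\kappa$, so Cauchy–Schwarz proves (15).

Now let $|s_0|,|s_1|\le Mn^{2/3}$, so that $r=1+O(n^{-1/3})$. For $s_1-s_0\ge1$, take $a_+=e^\eta$ and $a_-=e^{-\eta}$ with $\eta=\pm(s_1-s_0)^{-1/2}$. The integrand in (15) is $O(\eta^2+|\eta|n^{-1/3})$. Hence
$$\mathbb E\exp\frac{|\lambda_i(s_1)-\lambda_i(s_0)|}{\sqrt{s_1-s_0}}\le C_M .$$
Taking $a_\pm=e$ instead bounds an exponential moment of the number of jumps of row $i$ in a unit interval. So on this time range, with probability tending to $1$, interpolation changes $\lambda_i$ by at most $\log^2n$.

By (14) and Kolmogorov's criterion, $(\mathcal L^n)$ is tight. Fix a subsequential limit $\mathcal L$. Its curves are locally Hölder of every order below $1/2$, and its fixed-time laws are given by (14).

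**Step 3: the limit curves do not touch.** The two-point function of the Airy point process is smooth, nonnegative and zero on the diagonal. So it is $O((a-b)^2)$ on compact sets. The probability that two points in a given compact set lie within $\varepsilon$ of each other is thus $O(\varepsilon^3)$.

Suppose two curves touch at a point of $(-M,M)^2$. By Hölder continuity, for all large $j$ there is a time in $j^{-1}\mathbb Z\cap[-M,M]$ at which two curves lie in $[-M,M]$ and are within $j^{-2/5}$ of each other. For a given $j$ this event has probability $O(j\cdot j^{-6/5})$, which tends to $0$. By Fatou's lemma, almost surely $\mathcal L_1>\mathcal L_2>\cdots$ everywhere.

**Step 4: the Gibbs property.** Fix $k$ and a compact interval $I$. Construct $\tilde\lambda$ from $\lambda$ by replacing the first $k$ rows on $n^{2/3}I$ by independent bridges with the same endpoints. These are bridges of the continuous-time simple random walk with rate $1$ in each direction. Given the endpoints, their density with respect to Lebesgue measure on jump times is constant.

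Fix $\varepsilon>0$. Call a configuration *good* if it has at most $n^3$ jumps and $\lambda_i-\lambda_{i+1}\ge\varepsilon n^{1/3}$ on $n^{2/3}I$ for all $i\le k$. By (2), (3) and (12), in a good configuration on this interval:

* a jump in one of the first $k$ rows has weight $1+O(\rho^{\varepsilon n^{1/3}})$;
* a jump in a lower row has weight $1+O(\rho^{\varepsilon n^{1/3}})$ times a number determined by the lower rows alone.

Hence exchanging two good configurations changes the joint density of $(\lambda,\tilde\lambda)$ by a factor $1+o(1)$, uniformly.

The bound on the number of jumps holds for both configurations with probability tending to $1$. For $\lambda$ this follows from Step 1. For $\tilde\lambda$ it follows because the bridges have duration $O(n^{2/3})$ and displacements of order $n^{1/3}$ in probability.

By the invariance principle for bridges, the rescaled pair converges along our subsequence to $(\mathcal L,\tilde{\mathcal L})$. Here $\tilde{\mathcal L}$ is obtained from $\mathcal L$ by resampling the first $k$ curves on $I$ as free Brownian bridges of variance $2$. Let $\mathcal O$ be the event that the first $k+1$ curves are strictly ordered on $I$. Test against bounded continuous functions that vanish unless these gaps exceed $2\varepsilon$ in both configurations, and let $\varepsilon\to0$. This shows that the law of $(\mathcal L,\tilde{\mathcal L})$, restricted to $\mathcal O\times\mathcal O$, is symmetric.

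Condition on the data that the two ensembles share. They are then independent, with laws $\mathsf P$ and $\mathsf Q$ say, where $\mathsf Q$ is the free bridge law. By Step 3, $\mathsf P(\mathcal O)=1$ and $\mathsf Q(\mathcal O)>0$. The symmetry says $\mathsf P\otimes\mathsf Q|_{\mathcal O}=\mathsf Q|_{\mathcal O}\otimes\mathsf P$, and so $\mathsf P=\mathsf Q(\,\cdot\mid\mathcal O)$. This is the Brownian Gibbs property for the top $k$ curves. The property for any block of consecutive curves follows by further conditioning.

**Step 5: identification.** By (14), $\mathcal L_1(u)+u^2$ has law $F_2$ for every $u$. So the theorem of [AH] applies. Since $\mathcal A_1(u)$ also has law $F_2$ and is independent of $\mathfrak lu+\mathfrak c$, the characteristic function of $\mathfrak lu+\mathfrak c$ equals $1$ near the origin. Taking $u=0$ and $u=1$ gives $\mathfrak l=\mathfrak c=0$ almost surely. Every subsequential limit is therefore $(\mathcal A_i(u)-u^2)_{i\ge1}$. ∎
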